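\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bd}{\partial\Sigma}

\begin{document}
\title{Poincar\'e maps of unipotent flows are mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The BCZ map, devised in \cite{BCZ} for the study of Farey fractions, is a
Poincar\'e map of the horocycle flow \cite{AC}. Cheung and Quas \cite{CQ} showed
that it is weakly mixing, and Artiles \cite{A} extended this to the analogous
sections for lattice surfaces. Artiles, Best and Bordignon \cite{ABB} recently
showed that the BCZ map is mixing. These proofs depend on the self-similarity
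of the section under the geodesic flow.

We show that mixing requires neither self-similarity nor any mixing property of
the flow. For every ergodic unipotent flow on a finite volume homogeneous space,
given by a subgroup that is not normal, the return map to every transverse disc
with analytic boundary is mixing of all orders. This includes all ergodic
nilflows other than linear flows on tori, with no Diophantine condition. For
semisimple groups, every piecewise smooth section gives mixing of all orders up
to a finite period. Mixing was previously known for specially constructed
measurable sections \cite{FO}, and for a dense set of smooth time changes of
nilflows \cite{AFRU}.

The proof turns the near-encounters of an orbit with the boundary of the section
into a planar point process, and applies the ``one extra return'' argument of
\cite{CQ} to a scaling limit of that process.

We obtain no rate of mixing and do not determine the spectral type.
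\end{abstract}

\maketitle

A Poincar\'e map records the successive visits of a flow to a transverse
hypersurface. Our flows come from a Lie group $G$ acting smoothly on a
$d$-dimensional manifold $X$ and preserving a probability measure $\mu$ with
smooth positive density. We identify elements of the Lie algebra $\mathfrak g$
with the vector fields that they generate. We fix $U\in\mathfrak g$ and assume
throughout that the flow $u_t=\exp(tU)$ is ergodic. It is \emph{unipotent} if
$\ad U$ is nilpotent.

Let $\widehat\Sigma$ be a smooth embedded hypersurface transverse to $U$, and let
$m$ be the measure on it for which $d\mu=dm\,dt$ in flow boxes. A \emph{section}
is a set $\Sigma\subset\widehat\Sigma$, closed in $X$, with $0<m(\Sigma)<\infty$,
whose boundary $\bd$ in $\widehat\Sigma$ is piecewise smooth. By this we mean that
$\bd$ is covered by finitely many compact smooth $(d-2)$-dimensional
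submanifolds, possibly with boundary, and that $\Sigma$ is a smooth manifold
with boundary away from a closed set of $(d-2)$-dimensional measure zero. We
rescale $U$ so that $m(\Sigma)=1$. The first return map $T$ is then an ergodic
automorphism of $(\Sigma,m)$, and the return time $\rho$ has mean 1.

Recall that $T$ is \emph{mixing of all orders} if
$$
\int\prod_{j=0}^k f_j\circ T^{n_j}\,dm\longrightarrow\prod_{j=0}^k\int f_j\,dm
\quad\text{as }\min_j(n_{j+1}-n_j)\to\infty,
$$
for every $k$ and all bounded measurable $f_0,\dots,f_k$.

\begin{thm}\label{thm:disc}
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $u_t$ be an
ergodic unipotent flow on $X=G/\Gamma$ such that $\{u_t\}$ is not normal in $G$.
Let $\Sigma$ be a smoothly embedded closed $(d-1)$-disc, transverse to the flow,
whose boundary is real analytic. Then $T$ is mixing of all orders.
\end{thm}

The condition on $\{u_t\}$ is automatic if $G$ is semisimple. Among ergodic
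nilflows it excludes only the linear flows on tori. It cannot be dropped: a
linear flow on $\T^2$ induces interval exchanges, which are never mixing
\cite{K}. Passing to suspensions, we find that the time-one map of the horocycle
flow induces a mixing map on every small ball. Likewise the skew shift
$(x,y)\mapsto(x+\alpha,y+x)$, although it is distal, induces a mixing map on every
embedded round disc, for every irrational $\alpha$.

Theorem \ref{thm:disc} comes from a criterion that applies to all sections.
Suppose that $Y,Z\in\mathfrak g$ and $\kappa\in\R$ satisfy
\begin{equation}\label{eq:shear}
[U,Y]=Z,\qquad [Z,U]=\kappa U,
\end{equation}
and put $a_s=\exp(sZ)$. Then $a_su_t=u_{e^{\kappa s}t}a_s$. The \emph{plane} of
$x\in X$ is the map $(s,t)\mapsto a_su_tx$. We draw $t$ horizontally and $s$
vertically, so that horizontal lines are orbits of the flow. A \emph{hit} is a
point $(s,t)$ with $a_su_tx\in\bd$, and it is a hit \emph{to} $E$ if
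$a_su_tx\in E$. If $p=a_su_tx$, then the planes of $x$ and $p$ are related by
\begin{equation}\label{eq:recentre}
a_{s'}u_{t'}x=a_{s'-s}\,u_{e^{\kappa s}(t'-t)}\,p.
\end{equation}

Let $\beta$ be the finite measure on $\bd$ obtained by contracting the density of
$\mu$ with $Z$ and $U$. It is carried by the manifold $B$ of smooth boundary
points $p$ at which $T_pX=T_p\bd\oplus\R Z\oplus\R U$. Near a hit to $p\in B$, the
preimage of $\Sigma$ in the plane is an arc that is transverse to the horizontal
and has the hit as an endpoint. The \emph{sign} $\varepsilon(p)$ is $+1$ if this
arc lies above the hit, and $-1$ if it lies below.

Let $B_1$ be the set of $p\in B$ whose orbit meets $\bd$ only in $B$, and only at
finitely many times, all of them non-negative. The \emph{charge} of $p\in B_1$
is the sum of the signs at these times. Let $\nu_c$ be the $\beta$-measure of the
set of points of $B_1$ with charge $c$, and define
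$$
q=\gcd\{c\in\Z\colon \nu_c>0\},
$$
with $q=0$ if no non-zero charge has positive measure.

\begin{thm}\label{thm:main}
Suppose that \eqref{eq:shear} holds, and let $\Sigma$ be a section with $q\ne0$.
Then for some divisor $\ell$ of $q$, the section splits into $\ell$ sets that are
cyclically permuted by $T$, on each of which $T^\ell$ is mixing of all orders.
Moreover:
\begin{enumerate}
\item[(a)] if $\kappa\ne0$, then $q\ne0$ for every section;
\item[(b)] if $B\ne\emptyset$ and $\beta$-almost every boundary point never returns
to $\bd$ in positive time, then $q=1$.
\end{enumerate}
\end{thm}

A period can occur. If $\Sigma$ is compact and $\delta>0$ is small, the return map
to $\Sigma\cup u_\delta\Sigma$ exchanges the two copies.

\begin{cor}\label{cor:ex}
\leavevmode
\begin{enumerate}
\item[(a)] If $G$ is semisimple and $u_t$ is unipotent, then the return map to
every section is mixing of all orders up to a finite period.
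\item[(b)] The BCZ map is mixing of all orders.
\item[(c)] Let $P$ be a real polynomial of degree at least $2$ with irrational
leading coefficient, and let $I\subset\T$ be a closed arc with $0<|I|<1$. Let
$d_1,d_2,\dots$ be the gaps between the successive $n\ge1$ with
$P(n)\bmod 1\in I$. For any $b_0,\dots,b_k$, the density of
$$
\{i\colon d_{i+h_0}=b_0,\dots,d_{i+h_k}=b_k\}
$$
exists. As $\min_j(h_{j+1}-h_j)\to\infty$, it tends to the product of the
densities of the sets $\{i\colon d_i=b_j\}$.
\end{enumerate}
\end{cor}

Mixing in (b) is the theorem of \cite{ABB}, and according to the recent preprint
\cite{O}, every mixing automorphism is mixing of all orders. We use neither
result.

The source of mixing is the following lemma on point processes. It says that if
pairs of points are no more frequent than in a Poisson process, then the total
charge in a growing strip, read as a phase, averages to zero. The last step of
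the proof isolates a single point by playing a term of order $a$ against one of
order $a^2$. That device is taken from \cite{CQ}.

\begin{lem}\label{lem:phase}
Let $\xi$ be a translation-invariant point process in $\R^2$ whose points carry
integer charges. Write $\xi(R)$ for the number of points in $R$, $\xi^c(R)$ for
the number with charge $c$, and $J(R)$ for the total charge. Suppose that there
are numbers $\nu_c\ge0$ with $\bar\nu=\sum_c\nu_c<\infty$ such that, for all $c,c'$
and all bounded rectangles $R,R'$,
\begin{gather}
\E\,\xi^c(R)=\nu_c|R|,\label{eq:first}\\
\E\big[\xi^c(R)\xi^{c'}(R')-\mathbf 1_{c=c'}\,\xi^c(R\cap R')\big]
\le\nu_c\nu_{c'}|R||R'|.\label{eq:second}
\end{gather}
Let $0\le\tau_1\le\dots\le\tau_k=1$ and $\theta_1,\dots,\theta_k\in\R/2\pi\Z$, and put
$$
\Theta(v)=\exp\Big(i\sum_{j=1}^k\theta_j\,J\big((0,v]\times(0,\tau_j]\big)\Big),
\qquad\vartheta=\sum_{j\colon\tau_j=1}\theta_j.
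$$
If $e^{ic\vartheta}\ne1$ for some $c$ with $\nu_c>0$, then
$\frac1A\int_0^A\Theta(v)\,dv\to0$ in $L^2$ as $A\to\infty$.
\end{lem}

\begin{proof}
After merging equal $\tau_j$ and discarding those that vanish, we may assume that
$0=\tau_0<\tau_1<\dots<\tau_k=1$ and $\vartheta=\theta_k$. Let $S_{v,\tau}$ be the
shift of configurations that brings $(v,\tau)$ to the origin. The operators
$F\mapsto\Theta(v)\,F\circ S_{v,0}$ form a strongly continuous semigroup of
unitaries. By the mean ergodic theorem the averages converge to some $\Psi$ with
$$
|\Psi|\le1,\qquad\Psi=\Theta(v)\,\Psi\circ S_{v,0}\quad\text{for every }v>0.
$$
In particular $|\Psi|$ is invariant under every $S_{v,0}$.

The functions $\Psi_h=\Psi\circ S_{0,h}$ and $\Theta_h(v)=\Theta(v)\circ S_{0,h}$
satisfy the same equation. Subtracting the two equations gives
\begin{equation}\label{eq:uniform}
\E\big[|\Theta_h(v)/\Theta(v)-1|^2\,|\Psi|^2\big]\le4\|\Psi_h-\Psi\|_2^2.
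\end{equation}
The right side does not depend on $v$, and tends to 0 with $h$.

Fix $a>0$ and take $v=a/h$. For small $h>0$ the rectangles
$R_j=(0,v]\times(\tau_j,\tau_j+h]$, $0\le j\le k$, are disjoint and have area $a$.
Let $R$ be their union. We have
$$
\Theta_h(v)/\Theta(v)=\exp\Big(i\sum_{j=1}^k\theta_j\big(J(R_j)-J(R_0)\big)\Big).
$$
This equals $e^{ic\vartheta}$ on the event $E=\{\xi^c(R_k)=\xi(R)=1\}$, and
$$
\mathbf 1_E\ge\xi^c(R_k)-\xi^c(R_k)(\xi(R)-1).
$$
The subtracted term is non-negative, and by \eqref{eq:second} its expectation is
at most $(k+1)\nu_c\bar\nu a^2$.

Since $|\Psi|$ is invariant, $\E[|\Psi|^2\xi^c(R_k)]$ does not change when
$\xi^c(R_k)$ is replaced by $M^{-1}\xi^c((0,Mv]\times(1,1+h])$, where $M$ is a
positive integer. By \eqref{eq:first} and \eqref{eq:second}, this variable has
mean $\nu_ca$ and variance at most $\nu_ca/M$. Hence
$\E[|\Psi|^2\xi^c(R_k)]=\nu_ca\|\Psi\|_2^2$, and \eqref{eq:uniform} yields
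$$
|e^{ic\vartheta}-1|^2\,\nu_c\big(a\|\Psi\|_2^2-(k+1)\bar\nu a^2\big)
\le4\|\Psi_h-\Psi\|_2^2.
$$
Letting $h\to0$ gives $\|\Psi\|_2^2\le(k+1)\bar\nu a$. As $a$ is arbitrary,
$\Psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We shall apply the lemma to a scaling limit of the set of hits. The map
$(s,t,p)\mapsto u_{-t}a_{-s}p$ from $\R^2\times\bd$ to $X$ pulls the density of
$\mu$ back to $e^{\kappa s}\,ds\,dt\,d\beta$. The area formula therefore gives, for
measurable $\phi\ge0$,
\begin{equation}\label{eq:area}
\int_X\sum_{\text{hits }(s,t)}\phi(s,t,a_su_tx)\,d\mu(x)
=\int\phi(s,t,p)\,e^{\kappa s}\,ds\,dt\,d\beta(p).
\end{equation}
Thus almost every plane has a locally finite set of hits, and has no hit to a
given $\beta$-null set. Also, a $\mu$-null set that is invariant under both flows
$u_t$ and $a_s$ is $\beta$-null. Consequently the plane of $\beta$-almost every
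$p$ also has no hit to a given $\beta$-null set.

Hits matter because they are the places where a return to $\Sigma$ is gained or
lost. Write $J'(R)$ for the sum of the signs of the hits in $R$.

\begin{lem}\label{lem:count}
Suppose that $R=[0,s]\times[0,t]$ contains finitely many hits, all to $B$ and all
in its interior, and that its vertical sides miss the preimage of $\Sigma$. Then
the number of visits to $\Sigma$ along the top of $R$, less the number along the
bottom, is $J'(R)$.
\end{lem}

Indeed, the preimage of $\Sigma$ in $R$ is a compact one-dimensional manifold
transverse to the horizontal. Each of its components runs upwards from the bottom
or a positive hit to the top or a negative hit.

We outline the rest of the argument. Moving $x$ to $a_{v/L}x$ hardly changes a
fixed observable, but it changes the number of returns up to time $L$ by the
charge in a rectangle of area $v$. A correlation at time $L$ can therefore be
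rewritten with a random average of powers of $T$ applied at the far end. The
weights of this average vary slowly along orbits, so they are independent of the
far endpoint. The spectral theorem then reduces the problem to Lemma
\ref{lem:phase}. The vector $Y$ is needed only to count pairs of hits.

To count these pairs, take non-negative $\chi,\chi'\in C_c^\infty(B)$ and define a
measure $\Lambda$ on $\R^2$ by
\begin{equation}\label{eq:Lambda}
\int\phi\,d\Lambda=\int_B\chi(p)\sum_{(s,t)\colon a_su_tp\in B}
\chi'(a_su_tp)\,\phi(s,t)\,d\beta(p).
\end{equation}
For $L\ge1$, let $\xi_L$ be the point process on $(X,\mu)$ that has a point at
$(v,\tau)=(Ls,t/L)$ for each hit $(s,t)$ to $B_1$, with the charge of $a_su_tx$.
Write $J_L$ for its total charge. We need the following claims.

\begin{claim}\label{claim:pairs}
The measure $\Lambda$ is locally finite, and there are constants $C,r$ such that
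\begin{equation}\label{eq:upper}
\Lambda\big([-\delta,\delta]\times\{r\le|t|\le M\}\big)\le C\delta M
\qquad(0<\delta\le\tfrac12,\ M\ge r).
\end{equation}
For non-negative $\eta\in C_c^\infty(\R)$ and $w\in C_c^\infty(\R\setminus\{0\})$,
\begin{equation}\label{eq:poisson}
\lim_{L\to\infty}\int\eta(Ls)\,w(t/L)\,d\Lambda
=\beta(\chi)\beta(\chi')\int\eta\int w.
\end{equation}
\end{claim}

\begin{claim}\label{claim:finite}
For $\beta$-almost every $p$, the orbit of $p$ contains a point of $B_1$.
\end{claim}

\begin{claim}\label{claim:limit}
Every sequence $L\to\infty$ has a subsequence along which $\xi_L$ converges to a
translation-invariant process $\xi$ satisfying \eqref{eq:first} and
\eqref{eq:second}. Convergence means that the counts and total charges in any
finitely many bounded rectangles converge jointly in law.
\end{claim}

For almost every $x$, let $\dots<t_0(x)\le0<t_1(x)<\cdots$ be the times at which its
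orbit visits $\Sigma$, and set $\pi x=u_{t_0(x)}x$. Then $T^n\pi x=u_{t_n(x)}x$.

\begin{claim}\label{claim:shift}
Let $f$ be bounded and measurable on $\Sigma$, and let $v>0$. If $n,L\to\infty$
with $n/L\to\tau\in[0,1]$, and $J=J_L((0,v]\times(0,\tau])$, then
$$
f\big(T^n\pi(a_{v/L}x)\big)-f\big(T^{n-J}\pi x\big)\longrightarrow0
\quad\text{in $\mu$-measure.}
$$
\end{claim}

We first deduce the theorem from the claims. Assume that $q\ne0$. Let
$\Sigma_0\subset\Sigma$ be a set of positive measure, invariant under some
$T^\ell$, and let $m_0$ be the normalized restriction of $m$ to it. Consider a
sequence of tuples $n_1<\dots<n_k$ of multiples of $\ell$ with $n_1\to\infty$, and
functions $f_0,\dots,f_k$ on $\Sigma$ bounded by 1. Let $\sigma_j$ be the spectral
measure of $f_j$ for $(\Sigma,m,T)$, on $\R/2\pi\Z$. Suppose that
\begin{enumerate}
\item[(i)] $T^\ell\times\dots\times T^\ell$ is ergodic on $(\Sigma_0^k,m_0^k)$;
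\item[(ii)] $\int\prod_{j=1}^kg_j\circ T^{n_j}\,dm_0\to\prod_{j=1}^k\int g_j\,dm_0$
for all bounded measurable $g_j$;
\item[(iii)] $\sigma_k$ has no atom $\theta$ with $q\theta=0$, and no atom at all if
$k>1$.
\end{enumerate}
We show that
\begin{equation}\label{eq:goal}
\int f_0\prod_{j=1}^kf_j\circ T^{n_j}\,dm_0\longrightarrow0.
\end{equation}

Put $L=n_k$. It suffices to treat subsequences along which $n_j/L\to\tau_j$ and
$\xi_L\to\xi$ as in Claim \ref{claim:limit}. Let $\mu_0$ be the image of
$m_0\times\mathrm{Leb}$ under the map $(p,y)\mapsto u_{y\rho(p)}p$ on
$\Sigma_0\times[0,1)$. Then $\mu_0\ll\mu$ and $\pi_*\mu_0=m_0$. The integral in
\eqref{eq:goal} equals $\int FH\,d\mu$, where
$$
F=(f_0\circ\pi)\frac{d\mu_0}{d\mu},\qquad H(x)=\prod_{j=1}^kf_j(T^{n_j}\pi x).
$$
As $a_s$ preserves $\mu$ and acts continuously on $L^1(\mu)$, replacing $H$ by
$H\circ a_{v/L}$ changes this integral by $o(1)$.

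Fix $A>0$. For $\mathbf b\in\Z^k$, let $w_{\mathbf b}(x)$ be the proportion of
$v\in[0,A]$ such that $J_L((0,v]\times(0,\tau_j])=b_j$ for all $j$. Averaging over
$v$ and using Claim \ref{claim:shift}, we see that the integral in
\eqref{eq:goal} has modulus at most $\|\bar H\|_{L^2(\mu_0)}+o(1)$, where
$$
\bar H(x)=\sum_{\mathbf b}w_{\mathbf b}(x)\prod_{j=1}^kf_j(T^{n_j-b_j}\pi x).
$$

Next we separate the weights from the endpoints. If
$W=w_{\mathbf b}w_{\mathbf b'}$ and the $g_j$ are bounded, we assert that
\begin{equation}\label{eq:indep}
\int W\prod_{j=1}^kg_j(T^{n_j}\pi x)\,d\mu_0
=\int W\,d\mu_0\prod_{j=1}^k\int g_j\,dm_0+o(1).
\end{equation}
(For the BCZ map, the same almost invariance of the number of extra returns is
used in \cite{ABB}.) The map $\widehat T(p,y)=(T^\ell p,y)$ preserves $\mu_0$, and
moves each point forward along its orbit by a time that does not depend on $L$.
Set $\tau_0=0$. If this time is at most $hL$, and $\xi_L$ has no point in the
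rectangles $(0,A]\times(\tau_j,\tau_j+h]$, $0\le j\le k$, then $W(\widehat Tx)=W(x)$.
By \eqref{eq:area}, the second condition fails on a set of $\mu$-measure $O(h)$.
Hence $W\circ\widehat T-W\to0$ in $\mu_0$-measure.

For fixed $M$, we may therefore replace the product on the left of
\eqref{eq:indep} by
$$
\frac1M\sum_{l=0}^{M-1}\prod_{j=1}^kg_j(T^{n_j+l\ell}\pi x),
$$
with error $o(1)$. By (ii), the $L^2(\mu_0)$ distance from this function to
$\prod_j\int g_j\,dm_0$ converges to the $L^2(m_0^k)$ distance from the $M$th
ergodic average of $g_1\otimes\dots\otimes g_k$ to its mean. By (i), that distance
tends to 0 as $M\to\infty$. This proves \eqref{eq:indep}.

By \eqref{eq:area} and the finiteness of $\sum\nu_c$, the weights are supported in
a fixed finite subset of $\Z^k$ outside a set of arbitrarily small measure,
uniformly in $L$. So we can expand $|\bar H|^2$ and apply \eqref{eq:indep} term by
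term. With $\sigma=\sigma_1\times\dots\times\sigma_k$, this gives
\begin{align*}
\|\bar H\|_{L^2(\mu_0)}^2
&=\int\Big\|\sum_{\mathbf b}w_{\mathbf b}(x)\bigotimes_{j=1}^kf_j\circ T^{-b_j}
\Big\|_{L^2(m_0^k)}^2d\mu_0(x)+o(1)\\
&\le m(\Sigma_0)^{-k}\int Q_L\,d\mu_0+o(1),
\end{align*}
where
$$
Q_L(x)=\int\Big|\sum_{\mathbf b}w_{\mathbf b}(x)e^{i\mathbf b\cdot\theta}\Big|^2
\,d\sigma(\theta)\le1.
$$
The sum in $Q_L$ is the average of Lemma \ref{lem:phase}, formed with $\xi_L$ in
place of $\xi$. Expanding its square and using Claim \ref{claim:limit}, we get
$$
\int Q_L\,d\mu\longrightarrow
\int\E\Big|\frac1A\int_0^A\Theta(v)\,dv\Big|^2\,d\sigma(\theta).
$$
By (iii), $e^{iq\vartheta}\ne1$ for $\sigma$-almost every $\theta$. For such $\theta$,
some $c$ with $\nu_c>0$ has $e^{ic\vartheta}\ne1$. Lemma \ref{lem:phase} shows that
the last integral tends to 0 as $A\to\infty$. Since $0\le Q_L\le1$ and
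$\mu_0\ll\mu$, so does $\limsup_L\int Q_L\,d\mu_0$. This proves \eqref{eq:goal}.

Apply \eqref{eq:goal} first with $k=\ell=1$ and $\Sigma_0=\Sigma$, when (i) and (ii)
are automatic. It shows that $f\circ T^n\to0$ weakly for every bounded $f$
orthogonal to the $T^q$-invariant functions. In particular, such an $f$ has
continuous spectral measure. As $T$ is ergodic, the $T^q$-invariant
$\sigma$-algebra has $\ell$ atoms for some $\ell\mid q$, and $T$ permutes them
cyclically. Let $\Sigma_0$ be one of them. We have just shown that $T^\ell$ is
mixing on $\Sigma_0$, so (i) holds for every $k$.

If $T^\ell$ mixes any $k$ functions on $\Sigma_0$, then (ii) holds whenever the gaps
between the $n_j$ tend to infinity. Condition (iii) holds for every bounded $f_k$
of mean zero supported in $\Sigma_0$. Writing a general $f_k$ as such a function
plus a multiple of $\mathbf 1_{\Sigma_0}$, we deduce from \eqref{eq:goal} that
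$T^\ell$ mixes any $k+1$ functions. The main assertion follows by induction.

For (b), Claim \ref{claim:finite} and the remarks after \eqref{eq:area} show that
$\beta(B_1)>0$, and almost every point of $B_1$ has charge $\pm1$.

For (a), put $D(p)=\sup\{|t|\colon u_tp\in\bd\}$, which is finite almost everywhere
by Claim \ref{claim:finite}. Let $R=(0,s]\times(0,t]$ with $s\le1$. Write $e(R)$ for
the number of hits in $R$ whose horizontal line also carries a hit outside $R$.
Such a hit, to the point $p$, lies within $e^{|\kappa|}D(p)$ of a vertical side.
Hence \eqref{eq:area} and dominated convergence give
\begin{equation}\label{eq:edge}
\int e(R)\,d\mu\le Cs\int\min(D,t)\,d\beta=s\cdot o(t)\quad\text{as }t\to\infty.
\end{equation}
If $q=0$, then $|J'(R)|\le e(R)$ almost surely. For fixed $s$, the almost sure
limit of $J'(R)/t$ given by the ergodic theorem is then 0. On the other hand,
$\Sigma$ is closed and $\mu$-null, so
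\begin{equation}\label{eq:side}
E_s=\{x\colon a_{s'}x\notin\Sigma\text{ for }0\le s'\le s\}
\quad\text{has }\mu(E_s)\to1\text{ as }s\to0.
\end{equation}
Fix a small $s>0$ and a typical $x\in E_s$, and let $t\to\infty$ with $u_tx\in E_s$.
The top and bottom of $R$ carry $e^{\kappa s}t+o(t)$ and $t+o(t)$ visits. Lemma
\ref{lem:count} gives $J'(R)/t\to e^{\kappa s}-1$. Thus $q=0$ forces $\kappa=0$.

We now prove the four claims.

\begin{proof}[Proof of Claim \ref{claim:pairs}]
This is a shearing argument in the tradition of Marcus \cite{M}, carried out on
the boundary of the section. Let $\Lambda^*$ be defined like $\Lambda$, using
cutoffs that equal 1 on the supports of $\chi$ and $\chi'$. For compact $K\subset B$,
the map $(s,t,p)\mapsto a_su_tp$ on $\R^2\times B$ is injective near
$\{(0,0)\}\times K$. By \eqref{eq:recentre}, the hits to $K$ in a strip
$|s|\le s_0$ are then uniformly separated, in every plane. This gives local
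finiteness, and
\begin{equation}\label{eq:trivial}
\Lambda^*([-1,1]\times[t,t+1])\le C\quad\text{for all }t.
\end{equation}

Let $V=Y+\alpha Z+\alpha'U$ be the smooth vector field on $B$ obtained by projecting
$Y$ to $TB$ along $Z$ and $U$. Suppose that $p'=a_su_tp$ with $p,p'\in B$. By the
implicit function theorem, $s$, $t$ and $p'$ vary smoothly as $p$ moves along $V$.
From \eqref{eq:shear} we have
$$
\Ad(u_t)Z=Z-\kappa tU,\qquad\Ad(u_t)Y=Y+tZ-\tfrac12\kappa t^2U,
$$
and so
$$
\dot p'=\Ad(a_s)Y+\big(\dot s+t+\alpha(p)\big)Z
+e^{\kappa s}\big(\dot t+O(1+t^2)\big)U.
$$
This vector is tangent to $B$. Hence, uniformly for $|s|\le1$ and for $p,p'$ in
compact subsets of $B$,
$$
\dot p'=O(1),\qquad\dot s=-t+O(1),\qquad\dot t=O(1+t^2).
$$

Let $\phi$ be smooth with compact support in $[-1,1]\times\R$. The integrand $F(p)$
on the right of \eqref{eq:Lambda} is smooth and compactly supported on $B$, so
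$\int VF\,d\beta=-\int F\operatorname{div}_\beta V\,d\beta$. The estimates above turn
this identity into
$$
\Big|\int t\,\partial_s\phi\,d\Lambda\Big|\le C\int|\partial_s\phi|\,d\Lambda
+C\int\big(|\phi|+(1+t^2)|\partial_t\phi|\big)\,d\Lambda^*.
$$
Let $\eta_1,\eta_2$ be smooth probability densities supported in $[-\delta,\delta]$,
where $\delta\le1$, and take
$$
\phi(s,t)=\frac{w(t/L)}t\int_{-\infty}^s(\eta_1-\eta_2).
$$
Writing $I_L(\eta_i)=\frac1L\int\eta_i(s)w(t/L)\,d\Lambda$, we obtain for $L\ge1$
\begin{equation}\label{eq:compare}
\begin{split}
|I_L(\eta_1)-I_L(\eta_2)|\le{}&\frac{C_w}L\big(I_L(\eta_1)+I_L(\eta_2)\big)\\
&+\frac{C_w}L\,\Lambda^*\big([-\delta,\delta]\times L\supp w\big).
\end{split}
\end{equation}
Here $C_w$ does not depend on $\eta_1$, $\eta_2$, $\delta$ or $L$.

First take $\delta=1$ and fix $\eta_2$. By \eqref{eq:trivial}, both $I_L(\eta_2)$ and
the last term of \eqref{eq:compare} are bounded. So $I_L(\eta_1)$ is bounded for
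$L\ge\max(1,2C_w)$, uniformly in $\eta_1$. To obtain \eqref{eq:upper}, choose
$w\ge1$ on $\{1\le|t|\le2\}$, choose $\eta_1$ to be at least a constant multiple of
the uniform density on the interval in question, and sum over dyadic $L$.

Now \eqref{eq:upper} applies to $\Lambda^*$ too. So for $\delta\le\frac12$ and large
$L$, the last term of \eqref{eq:compare} is $O(\delta)$. By the ergodic theorem and
\eqref{eq:area}, for $\mu$-almost every $x$ we have the vague convergence
$$
\frac1L\sum_{\text{hits }(s,t)}\chi'(a_su_tx)\,\delta_{(s,t/L)}
\longrightarrow\beta(\chi')\,e^{\kappa s}\,ds\,d\tau.
$$
By \eqref{eq:recentre}, the set of such $x$ is invariant under both flows. It
therefore contains $\beta$-almost every point. For fixed $\eta_2$, bounded
convergence gives
$$
I_L(\eta_2)\longrightarrow\beta(\chi)\beta(\chi')\int\eta_2(s)e^{\kappa s}\,ds\int w.
$$
To prove \eqref{eq:poisson} we may assume that $\int\eta=1$. Take
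$\eta_1(s)=L\eta(Ls)$ in \eqref{eq:compare}, let $L\to\infty$, and then let
$\delta\to0$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:finite}]
For $\beta$-almost every $p$ the orbit misses the null set $\bd\setminus B$. It
remains to see that it meets $B$ at only finitely many times. Let $K\subset B$ be
compact, and call $p\in K$ \emph{first} if $u_tp\notin K$ for all $t<0$. Letting
$\delta\to0$ in \eqref{eq:upper} shows that $\{t\colon u_tp\in K\}$ is bounded for
almost every $p\in K$. The orbit of such a $p$ contains a first point.

Let $E$ be the set of first points whose orbit meets $B$ at $M$ or more times in
$[-N,N]$. A horizontal line carries at most one hit to $E$. Each hit to $E$ in
$[0,1]\times[0,L]$ thus accounts for $M$ hits of its own in
$[0,1]\times[-e^{|\kappa|}N,L+e^{|\kappa|}N]$. Applying \eqref{eq:area} and letting
$L\to\infty$ gives $M\beta(E)\le\beta(B)$. Letting $N\to\infty$ and then $M\to\infty$,
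we find that the first points whose orbit meets $B$ infinitely often form a null
set. The orbit of almost every $p\in K$ misses this set. Exhausting $B$ by compact
sets finishes the proof.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:limit}]
By \eqref{eq:area}, the points of $\xi_L$ with charge $c$ have intensity
$\nu_ce^{\kappa v/L}\,dv\,d\tau$. Hence a subsequence converges in law, as point
processes on $\R^2\times\Z$, to some $\xi$. The same formula shows that points near
the edge of a given bounded rectangle are uniformly rare, as are points of large
charge inside it. This gives the stated form of convergence, and also
$\E\,\xi^c(R)\le\nu_c|R|$. By \eqref{eq:recentre} and the invariance of $\mu$, the law
of $\xi_L$ is preserved by
$(v,\tau)\mapsto(v-v_0,e^{\kappa v_0/L}(\tau-\tau_0))$ for any $(v_0,\tau_0)$. So $\xi$
is translation-invariant.

Let $K,K'\subset B_1$ be compact sets of points with charges $c$ and $c'$. Define
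$\Lambda_0$ by \eqref{eq:Lambda} with $\mathbf 1_K,\mathbf 1_{K'}$ in place of
$\chi,\chi'$, omitting the term $(s,t)=(0,0)$. An orbit is in $B_1$ at no more than
one time, so $\Lambda_0$ gives no mass to the line $s=0$. Let $\Lambda_0^L$ be its
image under $(s,t)\mapsto(Ls,t/L)$. We show that, for each compact rectangle $Q$,
\begin{equation}\label{eq:limsup}
\limsup_{L\to\infty}\Lambda_0^L(Q)\le\beta(K)\beta(K')|Q|.
\end{equation}
Choose smooth $\chi\ge\mathbf 1_K$ and $\chi'\ge\mathbf 1_{K'}$. By
\eqref{eq:poisson}, the part of $Q$ with $|\tau|\ge h$ contributes at most
$\beta(\chi)\beta(\chi')|Q|+o(1)$. By \eqref{eq:upper}, the part with
$r/L\le|\tau|\le h$ contributes $O(h)$. The remaining part contributes at most
$\Lambda_0([-C/L,C/L]\times[-r,r])$, which tends to 0. We get \eqref{eq:limsup} by
letting $h\to0$ and taking the infimum over $\chi$ and $\chi'$.

Consider the ordered pairs of distinct points of $\xi_L$ in $R\times R'$ that come
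from a hit to $K$ and a hit to $K'$. By \eqref{eq:recentre} and \eqref{eq:area},
their expected number is
$$
\int_Re^{\kappa v/L}\,\Lambda_0^L\big\{(v',\tau')\colon
(v+v',\tau+e^{-\kappa v/L}\tau')\in R'\big\}\,dv\,d\tau.
$$
By \eqref{eq:limsup} the integrand is uniformly bounded for large $L$, and the
integral has limit superior at most $\nu_c\nu_{c'}|R||R'|$. Given $\epsilon>0$, we
can choose $K$ and $K'$ so that, with probability at least $1-\epsilon$, these are
all the pairs in $R\times R'$ with charges $c,c'$. If $N$ denotes the variable in
brackets in \eqref{eq:second}, it follows that
$$
\E\min(N,M)\le\nu_c\nu_{c'}|R||R'|+M\epsilon.
$$
Letting $\epsilon\to0$ and then $M\to\infty$ proves \eqref{eq:second}.

Finally, the case $K'=K$, $R'=R$ shows that the number of points in $R$ coming
from $K$ is bounded in $L^2$, and hence uniformly integrable. Therefore
$\E\,\xi^c(R)\ge\beta(K)|R|$. Taking the supremum over $K$ gives \eqref{eq:first}.
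\end{proof}

\begin{proof}[Proof of Claim \ref{claim:shift}]
Put $s=v/L$. The law of $T^j\pi x$ has density $\rho\circ T^{-j}$ with respect to
$m$, and these densities are uniformly integrable. Moreover $a_s$ preserves $\mu$,
and the variables $J$ are tight. We may therefore assume that $f$ is the
restriction of a function in $C_c(X)$, and work on the event $J=b$ for a fixed
integer $b$.

Call $p\in\Sigma$ \emph{good} if, in the plane of $p$, the preimage of $\Sigma$ in
$[0,s]\times[-\epsilon,\epsilon]$ is a single arc that joins the bottom to the top
and misses the vertical sides. Any $p\in\Sigma\setminus\bd$ is good once $\epsilon$,
and then $s$, is small enough. So if $\epsilon$ is small and $L$ is large, the point
$p=T^{n-b}\pi x$ is good with probability close to 1. Let $p'\in\Sigma$ be the
upper end of its arc. Then $|f(p')-f(p)|$ is uniformly small.

In the plane of $x$, consider $R=[0,s]\times[0,t_{n-b}(x)+\epsilon]$ and
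$R_\tau=(0,s]\times(0,\tau L]$. By the ergodic theorem, $t_{n-b}(x)/L\to\tau$. By
\eqref{eq:area}, the probability of a hit in $[0,s]\times[(\tau-h)L,(\tau+h)L]$ is
$O(h)$. Hence $J'(R)=J'(R_\tau)$ with probability tending to 1. By Claim
\ref{claim:finite}, $J'(R_\tau)=J$ almost surely on the event $e(R_\tau)=0$. This
event has probability tending to 1 by \eqref{eq:edge}, or trivially if $\tau=0$.

By \eqref{eq:side} and the goodness of $p$, Lemma \ref{lem:count} applies to $R$
outside a set of small measure. The bottom of $R$ carries $n-b$ visits. So when
$J=b$, the top carries $n$ visits, the last of which is $p'$. That is,
$p'=T^n\pi(a_sx)$.
\end{proof}

This completes the proof of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
The line $\R U$ is not an ideal, so $\ad U$ induces a non-zero nilpotent map on
$\mathfrak g/\R U$. Choose $Y$ whose class is killed by the square of this map but
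not by the map itself. Then $Z=[U,Y]$ satisfies \eqref{eq:shear}, and $U,Z,Y$ are
linearly independent. In particular $d\ge3$, and the sphere $\bd$ is connected. We
check the hypotheses of Theorem \ref{thm:main}(b).

Projecting $Z$ along $U$ gives a nowhere vanishing vector field on $\Sigma$. If $B$
were empty, this field would be tangent to $\bd$, and its flow would preserve the
disc. Brouwer's theorem, applied to flow times tending to 0, would then produce a
zero. So $B\ne\emptyset$.

Lift the disc to $G$, and let $\Delta$ be the boundary of the lift. For
$\gamma\in\Gamma$, put
$$
C_\gamma=\{(g,t)\in\Delta\times(0,\infty)\colon u_tg\in\Delta\gamma\}.
$$
On this set $t$ is bounded away from 0, as $\Sigma$ is a compact transversal. It is
bounded above because $u_t$ lies in the compact set $\Delta\gamma\Delta^{-1}$, while
$\Ad(u_t)Y\to\infty$. So $C_\gamma$ is compact.

Flowing $\Delta\gamma$ for a short time sweeps out an analytic hypersurface. Near
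each of its points, $C_\gamma$ is therefore the graph of a continuous function over
the zero set of an analytic function on a connected open subset of $\Delta$. This
zero set is either null or the whole subset. The points of the second kind form an
open and closed part of $C_\gamma$, whose projection to $\Delta$ is open and
compact. If it were non-empty, it would be all of $\Delta$. Every boundary point
would then return to $\bd$, and hence return infinitely often, contrary to Claim
\ref{claim:finite}. So each $C_\gamma$ has null projection. As $\Gamma$ is
countable, almost no boundary point returns, and $q=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
For (a), the Jacobson--Morozov theorem places $U$ in an $\mathfrak{sl}_2$-triple.
This gives \eqref{eq:shear} with $\kappa=2$, and Theorem \ref{thm:main}(a) applies.

For (b), we use the result of \cite{AC} that the BCZ map, with Lebesgue measure, is
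the return map of the horocycle flow to the set $\Sigma$ of unimodular planar
lattices with a non-zero horizontal vector of length at most 1. This set is a
closed embedded half-cylinder of finite measure. Its boundary is the circle of
lattices $\Z(1,0)+\Z(y,1)$, $y\in\T$. Take $Z$ to generate the diagonal flow, which
changes the length of the horizontal vector, so that $B=\bd$. The horocycle flow
preserves first coordinates, and for irrational $y$ the only vector of the lattice
with first coordinate 1 is $(1,0)$. Such a lattice never returns to $\bd$, so
$q=1$.

For (c), let $N$ be the degree of $P$, let $\alpha$ be $N!$ times its leading
coefficient, and define on $\T^N$
$$
\Phi(x_1,\dots,x_N)=(x_1+\alpha,x_2+x_1,\dots,x_N+x_{N-1}).
$$
This map is minimal and uniquely ergodic \cite{F}. For a suitable starting point,
the last coordinate of the $n$th iterate is $P(n)$. Let $M$ be the linear part of
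$\Phi$. The suspension of $\Phi$ is a nilflow on
$(\R^N\rtimes\R)/(\Z^N\rtimes\Z)$, where $t\in\R$ acts by $M^t$. It satisfies
\eqref{eq:shear} with $Y=e_{N-1}$, $Z=e_N$ and $\kappa=0$.

Take $\Sigma=\{x\in\T^N\colon x_N\in I\}$ in the zero fibre, so that $B=\bd$. The
last coordinate of $\Phi^nx$ is $x_N+nx_{N-1}$ plus a function of the earlier
coordinates. So almost no boundary point returns to $\bd$, and $q=1$. By
minimality the return time to $\Sigma$ is bounded. A condition on finitely many
gaps therefore defines a finite Boolean combination of the sets $\Phi^{-n}\Sigma$,
which has null boundary. By unique ergodicity, the densities in (c) exist and equal
the $m$-measures of these sets. The assertion now follows because $T$ is mixing of
all orders.
\end{proof}

\end{document}
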